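\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ldist}{\mathcal{L}_{\mathsf{Dist}}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ini}{\operatorname{in}}

\title{From Random to Explicit Without Folding:\\ Reed--Solomon Codes With the Local Properties of Random Linear Codes}
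\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brakensiek, Chen, Dhar, and Zhang (2025) proved that explicit \emph{folded} Reed--Solomon codes have all local properties of random linear codes, up to an arbitrarily small loss in rate. Later explicit constructions with this guarantee are folded as well. We show that folding is unnecessary.

Our first main result is a deterministic polynomial-time construction of ordinary Reed--Solomon codes, over fields of polynomial size and any characteristic, that have the threshold rates of random linear codes up to an additive $\eps$. It covers every local profile defined over a fixed subfield of size at least the block length. It also covers every profile made of a bounded number of arbitrary subspaces. Our second main result gives explicit linear codes over fields of \emph{constant} size for the latter class.

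In particular, we obtain explicit Reed--Solomon codes over polynomial-size fields that achieve list-decoding capacity with list size $O(1/\eps)$. The evaluation points are drawn from subfields of pairwise coprime degrees, and the analysis is by Galois descent.
\end{abstract}

\section{Introduction}

For many tasks in coding theory the best code we know is a random one, and the difficulty is to write down a code that does equally well. Over large alphabets the usual remedy is \emph{folding}, in which several field elements are bundled into one symbol. Folding has been very successful, but it changes the object. A folded code is in general linear only over a subfield of its alphabet, and a folded Reed--Solomon code is no longer a Reed--Solomon (RS) code. In this paper we match random linear codes without folding. We first review the two lines of work involved.

\paragraph{Local Properties of Linear Codes.}
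A property is local if its failure is witnessed by a few codewords. The main examples are list-decodability and list-recoverability. Building on \cite{MRRSW20}, Levi, Mosheiff, and Shagrithaya \cite{LMS25} described such witnesses by \emph{local profiles} and computed the rate at which a random linear code (RLC) begins to contain a given profile. Random RS codes \cite{LMS25,GGSW26} and random algebraic geometry (AG) codes \cite{YZ26} have the same thresholds.

Brakensiek, Chen, Dhar, and Zhang \cite{BCDZ25} showed that subspace design codes, and hence explicit folded RS codes \cite{GK16}, avoid all the profiles that RLCs avoid. Expander-based constructions of Jeronimo and Shagrithaya \cite{JS25} and of Goyal, Guruswami, and Hsieh \cite{GGH26} reach constant alphabet size. All of these explicit codes are folded.

\paragraph{Explicit Reed--Solomon Codes.}
Random RS codes attain the generalized Singleton bound of Shangguan and Tamo \cite{ST23,BGM23}, and they approach it over fields of linear size \cite{GZ23,AGL24}. Explicit evaluation points have been much harder to find. The constructions of \cite{ST23,Rot22,BDG24} meet the bound exactly, but need doubly exponential fields at constant rate. Recently Chatterjee, Ghosh, Guo, Gurjar, Raj, and Zhang \cite{CGGGRZ26} constructed $\mathrm{MDS}(3)$ RS codes, which correspond to list size two, over fields whose size is exponential in a quasi-polynomial.

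In a different direction, every RS code of large characteristic can be list decoded up to capacity with \emph{polynomial} list size \cite{BCPZZ26,Jer26,HKS26}. Constant list size requires a good choice of points. Near capacity, lists can grow with the block length over prime fields \cite{AGG26}, and can be superpolynomial over binary fields \cite{Zhu26}. To our knowledge, no explicit RS codes over polynomial-size fields were known to achieve capacity with constant list size.

\subsection{Our Results}

A \emph{$b$-local profile} over $\F_Q$ is a sequence $\cV=(V_1,\dots,V_n)$ of subspaces of $\F_Q^b$. A code $\cC\subseteq\F_Q^n$ \emph{contains} $\cV$ if it has distinct codewords $c_1,\dots,c_b$ with $(c_1[i],\dots,c_b[i])\in V_i$ for all $i$. We write $R_\cV$ for the threshold rate of RLCs (see Section~\ref{sec:profiles}). We measure the complexity of a profile in two ways.

\begin{definition}\label{def:width}
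A profile $\cV$ has \emph{at most $T$ types} if at most $T$ distinct subspaces occur in it. It has \emph{width at most $\Delta$} over a subfield $\F_q\subseteq\F_Q$ if there is an $\F_q$-subspace $Y$ of the ambient space, with $\dim_{\F_q}Y\le\Delta$, such that every $V_i$ is spanned over $\F_Q$ by $V_i\cap Y$.
\end{definition}

A $b$-local profile defined over $\F_q$ has width at most $b$. A $b$-local profile with at most $T$ types has width at most $bT$, whatever its subspaces are.

\subsubsection{Local Equivalence Between RLCs and Explicit Reed--Solomon Codes}

\begin{theorem}\label{thm:RS}
Fix $b\ge2$, $\Delta\ge1$, and $\eps\in(0,1)$. For all sufficiently large $n$ and every prime power $q\ge n$, one can compute in deterministic time $q^{O(1)}$ distinct points $\alpha_1,\dots,\alpha_n\in\F_Q$, where $Q=q^M$ and $M=O_{b,\Delta,\eps}(1)$, with the following property. Let $\cC_k$ be the RS code of dimension $k$ on these points. For every $k\in[n]$ and every $b$-local profile $\cV$ over $\F_Q$ of width at most $\Delta$ over $\F_q$,
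\begin{itemize}
\item[(1)] if $k/n\le R_\cV-\eps$, then $\cC_k$ does not contain $\cV$;
\item[(2)] if $k/n\ge R_\cV+\eps$, then $\cC_k$ contains $\cV$.
\end{itemize}
\end{theorem}

Identify $\F_Q$ with $\F_q^M$ and take $\Delta=b$. Item (1) then gives the guarantee that \cite{BCDZ25} prove for folded RS codes, for the same class of profiles. Here it holds for an ordinary RS code. The price is that $M$ is far larger than their folding parameter $O(b/\eps)$.

\begin{remark}
Some bound on the width is necessary. Every RS code with $k\ge2$ contains the profile $V_i=\langle(1,\alpha_i)\rangle$, whose threshold is at least $1/2$. Some slack $\eps$ is also to be expected, since meeting the generalized Singleton bound exactly requires exponentially large fields \cite{BDG24}.
\end{remark}

\subsubsection{Linear Codes over Constant-Size Fields}

The same argument works on algebraic curves.

\begin{theorem}\label{thm:AG}
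Fix $b\ge2$, $T\ge1$, $\eps\in(0,1)$, and a prime $p$. There is a power $Q$ of $p$ such that, for infinitely many $n$, one can construct in deterministic time $n^{O(1)}$ a chain of $\F_Q$-linear codes $\cC_1\subset\dots\subset\cC_n=\F_Q^n$ with $\dim\cC_k=k$, for which items (1) and (2) of Theorem~\ref{thm:RS} hold for every $b$-local profile over $\F_Q$ with at most $T$ types.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Codes with RLC thresholds & Explicit & Linear over alphabet & Alphabet size\\\hline
Random RS \cite{LMS25,GGSW26} & no & yes & $O(n)$\\
Random AG \cite{YZ26} & no & yes & $O(1)$\\
Folded RS \cite{BCDZ25} & yes & no & $n^{O(1)}$\\
Expander-based \cite{JS25,GGH26} & yes & no & $O(1)$\\\hline
RS (Theorem~\ref{thm:RS}) & yes & yes & $n^{O(1)}$\\
AG subcodes (Theorem~\ref{thm:AG}) & yes & yes & $O(1)$\\\hline
\end{tabular}
\caption{Comparison for a fixed local property, such as list-recoverability, and a fixed rate slack.}
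\end{table}

\subsubsection{Applications to List Decoding and Subspace Designs}

A code is \emph{$(\rho,L)$ average-radius list-decodable} if any $L+1$ distinct codewords have average relative distance more than $\rho$ from every word. For this property the evaluation points are especially simple.

\begin{theorem}\label{thm:LD}
Fix $L\ge1$ and $\eps\in(0,1)$, and let $D=\lceil4L/\eps\rceil$ and $q\ge n\ge D$. Let $m_1,\dots,m_D$ be distinct primes that do not divide $q$ and are at least $2^{L+2}L/\eps$. Let $\beta_j$ have degree $m_j$ over $\F_q$. Choose any $n$ points of the form
\[
a+\beta_j\qquad(a\in\F_q,\ j\in[D]),
\]
at most $\lceil n/D\rceil$ for each $j$. For every $k$, the RS code of dimension $k$ on these points, over $\F_{q^M}$ with $M=m_1\cdots m_D$, is $\bigl(\frac{L}{L+1}(1-\frac kn-\eps),L\bigr)$ average-radius list-decodable.

Explicit linear codes with the same guarantee exist over a field of size $O_{L,\eps}(1)$.
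\end{theorem}

The smallest admissible primes give $M=\exp\bigl(O(\frac L\eps(L+\log\frac1\eps))\bigr)$. With $L=\lceil1/\eps\rceil$, the radius is at least $1-k/n-2\eps$. If $q$ is a prime in $(n,2n]$ and the rate is constant, then the large-characteristic decoder of \cite{BCPZZ26} (see \cite{HKS26}) finds the list in polynomial time.

\begin{corollary}\label{cor:design}
Let $\cC_k$ be as in Theorem~\ref{thm:RS} with $\Delta\ge b$ and $E=\F_q$, or as in Theorem~\ref{thm:AG} with $T\ge p^{b^2}$ and $E=\F_p$. Then $\cC_k$ is an $\eps$-slacked $b$-subspace designable code over $E$. That is, every $E$-subspace $W\subseteq\cC_k$ of dimension $r\le b$ satisfies
\[
\sum_{i=1}^n\dim_E\{c\in W: c[i]=0\}\le(k+\eps n)\,r .
\]
\end{corollary}

Results proved for subspace design codes, such as the near-optimal list-recovery bound of \cite{BCDZ25lr}, therefore apply to these explicit linear codes.

\paragraph{Related Techniques.}
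Tamo, Ye, and Barg \cite{TYB19} used evaluation points of distinct prime degrees for the repair problem. Guruswami and Xing \cite{GX13} used Frobenius conjugates of the message to list decode. The span of the solutions over a function field is the central object in the analysis of random RS codes in \cite{LMS25}. Our proof that this span descends to the base field is modeled on the descent of the Harder--Narasimhan filtration \cite{HN75}. Other debts are noted where they occur.

\subsection*{Open Questions}
\begin{itemize}
\item Random RS codes need only fields of size $O(n)$. We do not achieve this, and our method cannot, because it places almost all evaluation points in a proper subfield. Can explicit RS codes over fields of size $n^{1+o(1)}$ attain the RLC thresholds?
\item The constant $Q$ in Theorem~\ref{thm:AG} is enormous. Can it be brought close to the field size that RLCs need?
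\item Can our codes be list decoded up to capacity in polynomial time in small characteristic?
\end{itemize}

\subsection*{Organization}
Section~\ref{sec:prelim} sets up profiles and configurations of points. Section~\ref{sec:descent} contains the descent argument for profiles over $\F_q$, and Section~\ref{sec:width} extends it to bounded width. Section~\ref{sec:threshold} deduces the thresholds. Section~\ref{sec:construct} gives the constructions and proves Theorems~\ref{thm:RS} and~\ref{thm:AG}. Section~\ref{sec:apps} proves Theorem~\ref{thm:LD} and Corollary~\ref{cor:design}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $x^+=\max(x,0)$. For $V\subseteq\F^b$, we write $V^\perp$ for its annihilator. We use two standard facts.
\begin{itemize}
\item \emph{Galois descent.} If $E'/E$ is a finite Galois extension, then every $\Gal(E'/E)$-stable subspace of $(E')^b$ has the form $U\otimes E'$ with $U\subseteq E^b$.
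\item \emph{Moore's criterion.} If $x_1,\dots,x_r$ are linearly independent over $\F_q$, then $\det(x_c^{q^t})_{0\le t<r,\,c\in[r]}\ne0$.
\end{itemize}

\subsection{Local Profiles and Critical Subspaces}\label{sec:profiles}

It is convenient to allow a profile $\cV=(V_1,\dots,V_n)$ on any finite-dimensional space $B$ over a finite field $E$. Its \emph{dimension} is $\dim B$. Passing to the image under a linear map increases neither the number of types nor the width. Following \cite{LMS25}, the \emph{potential} of $U\subseteq B$ at rate $\tau$ is
\[
\Phi(\cV,U,\tau)=\tau n\dim U-\sum_{i=1}^n\bigl(\dim U-\dim(U\cap V_i)\bigr).
\]
We call $\cV$ \emph{$\tau$-subcritical} if $\Phi(\cV,U,\tau)<0$ for all $U\neq0$. This property passes to smaller $\tau$, and it forces $\tau<1$ when $B\ne0$.

For $B=E^b$ with $b\ge2$, let $\Ldist$ be the set of subspaces that lie in no hyperplane $\{x_a=x_{a'}\}$ with $a\ne a'$. The threshold is
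\[
R_\cV=\min\{\tau:\text{some }U\in\Ldist\text{ has }\Phi(\cV,U,\tau)\ge\Phi(\cV,W,\tau)\text{ for all }W\subseteq U\}.
\]
By \cite[Theorem 4.4]{LMS25}, an RLC of rate at most $R_\cV-\eps$ avoids $\cV$, and an RLC of rate at least $R_\cV+\eps$ contains $\cV$, each with probability at least $1-|E|^{-\eps n+b^2}$.

Since $(U\cap V_i)+(W\cap V_i)\subseteq(U+W)\cap V_i$, the potential is supermodular:
\begin{equation}\label{eq:super}
\Phi(\cV,U+W,\tau)+\Phi(\cV,U\cap W,\tau)\ge\Phi(\cV,U,\tau)+\Phi(\cV,W,\tau).
\end{equation}
So a sum of maximizers of $\Phi(\cV,\cdot,\tau)$ is a maximizer, and there is a unique largest one. We call it the \emph{critical subspace} $U_\tau$. Note that $\cV$ is $\tau$-subcritical if and only if $U_\tau=0$.

\begin{lemma}\label{lem:critical}
Let $\cV$ be a profile on a space $B$ over $E$.
\begin{itemize}
\item[(a)] The image of $\cV$ in $B/U_\tau$ is $\tau$-subcritical.
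\item[(b)] If $B=E^b$ with $b\ge2$, then $U_\tau\in\Ldist$ if and only if $\tau\ge R_\cV$.
\item[(c)] For a finite extension $E'/E$, the critical subspace of $\cV\otimes E'$ is $U_\tau\otimes E'$. In particular, the threshold does not change.
\item[(d)] If $\cV$ is $\tau$-subcritical, then it stays so when $B$ and the $V_i$ are regarded as spaces over a subfield $E_0\subseteq E$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $U\supsetneq U_\tau$ we have $(V_i+U_\tau)\cap U=(V_i\cap U)+U_\tau$. So the potential of $U/U_\tau$ equals $\Phi(\cV,U,\tau)-\Phi(\cV,U_\tau,\tau)$, which is negative.

(b) If $U_\tau\in\Ldist$, then $U_\tau$ witnesses $R_\cV\le\tau$. Conversely, let $\tau\ge R_\cV$ and let $U$ attain $R_\cV$. Then $\Phi(\cV,U,\tau)\ge\Phi(\cV,U\cap U_\tau,\tau)$, so $U+U_\tau$ is a maximizer by \eqref{eq:super}. Hence $U\subseteq U_\tau$, and $U_\tau\in\Ldist$.

(c) By uniqueness, the critical subspace over $E'$ is Galois stable, so it is defined over $E$. Extension of scalars preserves potentials.

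(d) By uniqueness, the critical subspace over $E_0$ is stable under multiplication by $E^\times$, so it is an $E$-subspace. Its potential over $E_0$ is nonnegative and equals $[E:E_0]$ times its potential over $E$. It is therefore zero.
\end{proof}

\subsection{Configurations of Points}

We refer to \cite{Sti09} for function fields. Let $K$ be a function field with full constant field $\F_q$ and a rational place $P_\infty$. Let $\cL_d\subseteq K$ be the Riemann--Roch space of $dP_\infty$. Let $g\ge0$ be an integer such that
\[
\dim\cL_d\ge d+1-g\qquad\text{for all }d\ge0.
\]
We always have $\dim\cL_d\le d+1$. For RS codes, $K=\F_q(X)$, $g=0$, and $\cL_d$ consists of the polynomials of degree at most $d$.

Let $m_1,\dots,m_D$ be pairwise coprime, with product $M$. Put $Q=q^M$, $K'=K\F_Q$, and $\cL'_d=\F_Q\cL_d$. A nonzero function in $\cL'_d$ has at most $d$ zeros, counted with multiplicity. The group $G=\Gal(K'/K)=\Gal(\F_Q/\F_q)$ factors as $G_1\times\dots\times G_D$ with $|G_j|=m_j$. For $J\subseteq[D]$, write $G_J=\prod_{j\in J}G_j$.

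A \emph{point} is a rational place of $K'$ other than $P_\infty$. If $\sigma\in G$ fixes a point $P$, then $(\sigma f)(P)=\sigma(f(P))$ for all $f\in\cL'_d$.

\begin{definition}
A \emph{configuration} consists of distinct points $P_1,\dots,P_n$ and a partition $[n]=I_1\sqcup\dots\sqcup I_D$, such that $G_j$ fixes $P_i$ whenever $i\notin I_j$. For $T\in\mathbb N\cup\{\infty\}$, it is \emph{$(b,T,\eps)$-good} if the following hold.
\begin{itemize}
\item[(G1)] $|I_j|+g\le\eps n/(2b)$ for every $j$.
\item[(G2)] For every set of at most $T$ nonzero functions in $\cL_{bn}$ whose $\F_q$-span has dimension at most $2^b$, at most $\eps n/2$ of the $P_i$ are zeros of some member of the set.
\end{itemize}
\end{definition}

For RS codes, the condition on $G_j$ says that the points in class $I_j$ lie in $\F_{q^{m_j}}$. For a profile $\cV$ on a space $B$ over $\F_Q$, let
\[
\Sol_d(\cV)=\{f\in\cL'_d\otimes B: f(P_i)\in V_i\text{ for all }i\}.
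\]
For a profile over $\F_q$, we set $\Sol_d(\cV)=\Sol_d(\cV\otimes\F_Q)$.

\section{Good Configurations Avoid Subcritical Profiles over the Base Field}\label{sec:descent}

\begin{theorem}\label{thm:descent}
Fix a $(b,T,\eps)$-good configuration. Let $\cV$ be a profile over $\F_q$ of dimension at most $b$ with at most $T$ types. If $\cV$ is $(d/n+\eps)$-subcritical, then $\Sol_d(\cV)=0$.
\end{theorem}

\paragraph{Technical Overview.}
Consider first a rational function $z$ over $\F_Q$, of degree less than $(1/2-\eps)n$, that takes values in a small subset of $\F_q$ at all the points. For $\sigma\in G_j$, the functions $z$ and $\sigma z$ agree at every point outside the small class $I_j$. So they are equal. The groups $G_j$ generate $G$, so $z$ is defined over $\F_q$. But then $z$ takes the same few values at all conjugates of the points. There are far too many conjugates, unless $z$ is constant.

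In general, the role of $z$ is played by the $K'$-span of the solutions. We show that this span is defined over $K$ after a small increase in $d$. Condition (G2) then says that most of the points are in general position with respect to it, and a determinant count finishes the proof.

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let the ambient space be $\F_q^{s}$ with $s\le b$, and suppose $\Sol_d(\cV)\ne0$. Subcriticality gives $d+\eps n<n$. Let $N_e\subseteq(K')^{s}$ be the $K'$-span of $\Sol_e(\cV)$, and let $\delta=\max_j|I_j|+g\le\eps n/(2b)$.

\begin{claim}\label{clm:stable}
There is an $e\le d+\eps n/2$ such that $N_e$ is nonzero and $G$-stable.
\end{claim}

\begin{proof}
The $b+1$ spaces $N_d\subseteq N_{d+\delta}\subseteq\dots\subseteq N_{d+b\delta}$ have dimensions in $[b]$. So $N_e=N_{e+\delta}\neq 0$ for some $e\le d+(b-1)\delta$.

Fix $j$. Since $\dim\cL'_\delta>|I_j|$, some nonzero $z_j\in\cL'_\delta$ vanishes at $P_i$ for all $i\in I_j$. Let $\sigma\in G_j$ and $f\in\Sol_e(\cV)$. For $i\notin I_j$ we have $(\sigma f)(P_i)=\sigma(f(P_i))$. This lies in $V_i\otimes\F_Q$, because $V_i$ is defined over $\F_q$. Hence $z_j\cdot\sigma f\in\Sol_{e+\delta}(\cV)$, and so $\sigma f\in N_{e+\delta}=N_e$. Thus $N_e$ is stable under every $G_j$.
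\end{proof}

By Galois descent, $N_e=N\otimes_KK'$ for a subspace $N\subseteq K^{s}$ of some dimension $r\ge1$. For $V\subseteq\F_q^{s}$, put
\[
r_V=r-\dim_K\bigl(N\cap(V\otimes K)\bigr).
\]

\begin{claim}\label{clm:count}
$\sum_{i=1}^n r_{V_i}\le r(d+\eps n)$.
\end{claim}

\begin{proof}
Let $F$ be an $s\times r$ matrix whose columns lie in $\Sol_e(\cV)$ and form a basis of $N_e$. Write $F=F_0\Gamma$, where the columns of $F_0$ form a basis of $N$. Since $\F_Q$ spans $K'$ over $K$, there is $c\in\F_Q$ with $\Tr_{K'/K}(c\det\Gamma)\ne0$. For an $r\times s$ matrix $A$ over $\F_q$, define
\[
w_A=\Tr_{K'/K}\bigl(c\det(AF)\bigr)=\det(AF_0)\Tr_{K'/K}(c\det\Gamma).
\]
Then $\det(AF)=\lambda w_A$, where $\lambda\in K'\setminus\{0\}$ does not depend on $A$. Since $\det(AF)\in\cL'_{re}$, we have $w_A\in\cL_{re}\subseteq\cL_{bn}$. By the Cauchy--Binet formula, all the $w_A$ lie in one $\F_q$-space of dimension at most $\binom{s}{r}\le2^b$.

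Let $V$ be a subspace that occurs in $\cV$. The restrictions to $N$ of the functionals in $V^\perp$ span a $K$-space of dimension $r_V$. Choose $r_V$ of them that are independent on $N$. Add coordinate functionals to obtain a matrix $A_V$ over $\F_q$ with $\det(A_VF_0)\neq0$. If $V_i=V$, then $r_V$ rows of $A_VF$ vanish at $P_i$. Hence
\[
\operatorname{ord}_{P_i}\det(A_{V_i}F)\ge r_{V_i}.
\]

There are at most $T$ functions $w_{A_V}$, and all are nonzero. By (G2), for all but $\eps n/2$ indices $i$, none of them vanishes at $P_i$. For such an index,
\[
\operatorname{ord}_{P_i}\det(A_{V_1}F)=\operatorname{ord}_{P_i}\lambda=\operatorname{ord}_{P_i}\det(A_{V_i}F)\ge r_{V_i}.
\]
The nonzero function $\det(A_{V_1}F)$ has at most $re$ zeros, so these indices contribute at most $re$ to the sum. Each remaining index contributes at most $r$. The total is at most $re+r\eps n/2\le r(d+\eps n)$.
\end{proof}

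It remains to replace $N$ by a subspace over $\F_q$. A similar step appears in \cite{LMS25,YZ26}. Let $\mathcal O\subseteq K$ be the valuation ring of $P_\infty$, whose residue field is $\F_q$. For a $K$-subspace $N^*\subseteq K^{s}$, let $\ini(N^*)\subseteq\F_q^{s}$ be the reduction of $N^*\cap\mathcal O^{s}$. This module is a direct summand of $\mathcal O^{s}$, because the quotient is torsion-free. So $\dim\ini(N^*)=\dim N^*$.

Put $U=\ini(N)$, which has dimension $r$. We have $\ini(N\cap(V_i\otimes K))\subseteq U\cap V_i$, and therefore $r-\dim(U\cap V_i)\le r_{V_i}$. Claim~\ref{clm:count} now gives $\Phi(\cV,U,d/n+\eps)\ge0$. This contradicts subcriticality.
\end{proof}

\section{From the Base Field to Profiles of Bounded Width}\label{sec:width}

In this section the subspaces $V_i$ need not be Galois stable. Width is always taken over $\F_q$.

\begin{theorem}\label{thm:width}
For all $b,\Delta\ge1$ and $\eps\in(0,1)$ there is $b'\ge b$ with the following property. Fix a $(b',T+1,\eps/4)$-good configuration. Let $\cV$ be a profile over $\F_Q$ of dimension at most $b$, with at most $T$ types and width at most $\Delta$. If $\cV$ is $(d/n+\eps)$-subcritical, then $\Sol_d(\cV)=0$.
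\end{theorem}

\paragraph{Technical Overview.}
We treat a few elements of $\F_Q$ as formal symbols, which turns $\cV$ into a larger profile over $\F_q$. One solution $f$ yields $\Omega(n)$ independent solutions $hf$ of slightly higher degree. This leaves enough room for a dimension count, in the style of Siegel's lemma, to find a solution that uses only boundedly many symbols. We also need the symbols to stay independent over the field generated by the points. The next lemma shows that this holds once a few classes are discarded.

\begin{lemma}\label{lem:disjoint}
Let $S\subseteq\F_Q$ be an $\F_q$-subspace of dimension $h\ge1$. There is $J\subseteq[D]$ with $|J|<h$ such that an $\F_q$-basis of $S$ is linearly independent over the fixed field of $G_J$ in $\F_Q$.
\end{lemma}

\begin{proof}
Let $v\in\F_Q^h$ list a basis of $S$, and let $Z_J$ be the $\F_Q$-span of $\{\sigma v:\sigma\in G_J\}$. Start from $J=\varnothing$, and add an index to $J$ as long as some index enlarges $Z_J$. This stops with $|J|<h$. At that point $Z_J$ is stable under every $G_j$, so it contains all conjugates of $v$. By Moore's criterion, $Z_J=\F_Q^h$.

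Suppose $\langle c,v\rangle=0$, where the entries of $c$ are fixed by $G_J$. Then $\langle c,\sigma v\rangle=0$ for all $\sigma\in G_J$, and so $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $\kappa=\eps/(8b)$. Choose $t_0\ge1$ with $(1+\kappa)^{t_0}\ge(t_0+1)^{b\Delta}$. Put $H=(t_0+1)^{b\Delta}$ and $b'=bH$. By (G1),
\begin{equation}\label{eq:small}
|I_j|+g\le\frac{\eps n}{8bH}\qquad\text{for all }j.
\end{equation}
Let the ambient space be $\F_Q^{s}$, and suppose $0\ne f_0\in\Sol_d(\cV)$. As before, $d+\eps n<n$.

\medskip\noindent\textbf{Choosing the symbols.}
Let $Y$ be as in Definition~\ref{def:width}. Let $\Lambda$ be the $\F_q$-span of $1$ and the coordinates of a basis of $Y$. Each $V_i$ has a basis matrix $\Gamma_i$ with entries in $\Lambda$.

Let $S_t$ be the $\F_q$-span of all products of $t$ elements of $\Lambda$, with $S_0=\F_q$. These spaces increase with $t$, and $\dim S_t\le(t+1)^{b\Delta}$. By the choice of $t_0$, there is $t<t_0$ with
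\[
\dim S_{t+1}\le(1+\kappa)\dim S_t\qquad\text{and}\qquad\dim S_{t+1}\le H.
\]
Apply Lemma~\ref{lem:disjoint} to $S_{t+1}$. Let $J$ be the resulting set, let $\F'$ be the fixed field of $G_J$, and let $I=\bigcup_{j\in J}I_j$. By \eqref{eq:small}, $|I|\le\eps n/8$. For $i\notin I$, every function in $\bigcup_e\cL_e$ takes a value in $\F'$ at $P_i$.

\medskip\noindent\textbf{Finding a solution with few symbols.}
Let $e=\lfloor\eps n/2\rfloor$ and $d_1=d+e<n$. Fix an $\F_q$-basis $(\phi_\nu)$ of $\cL_{d_1}$. Consider the linear system
\begin{equation}\label{eq:system}
\sum_\nu x_\nu\phi_\nu(P_i)=\Gamma_iy_i\qquad(i\notin I)
\end{equation}
in the unknowns $x_\nu\in\F_Q^{s}$ and $y_i\in\F_Q^{\dim V_i}$. It has $N\le2bn$ scalar unknowns, and its coefficients lie in $\Lambda\cup\F'$. Every $hf_0$ with $h\in\cL'_e$ gives a solution. So the rank $\varrho$ of the system satisfies
\[
N-\varrho\ge e+1-g\ge\eps n/4\ge\kappa N>\kappa\varrho.
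\]

Keep $\varrho$ equations that imply the others. They define an $\F'$-linear map $(S_t\F')^N\to(S_{t+1}\F')^\varrho$, where $S\F'$ denotes the $\F'$-span of $S$. By the choice of $J$, the source has dimension $N\dim S_t$. The target has dimension at most $\varrho(1+\kappa)\dim S_t$, which is smaller. Hence \eqref{eq:system} has a nonzero solution with all entries in $S_t\F'$. Some $x_\nu$ is nonzero, since each $\Gamma_i$ has independent columns.

\medskip\noindent\textbf{Passing to a profile over $\F_q$.}
Let $\widetilde B=(S_{t+1})^{s}\subseteq\F_Q^{s}$. This is an $\F_q$-space of dimension at most $b'$. Define a profile $\widetilde\cV$ on it by
\[
\widetilde V_i=V_i\cap\widetilde B\quad(i\notin I),\qquad\widetilde V_i=\widetilde B\quad(i\in I).
\]
It has at most $T+1$ types. By Lemma~\ref{lem:critical}(d), it is $(d/n+\eps-|I|/n)$-subcritical. In particular, it is $(d_1/n+\eps/4)$-subcritical.

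By the choice of $J$, the multiplication map $\mu:\widetilde B\otimes_{\F_q}\F'\to\F_Q^{s}$ is injective, and its image contains every $x_\nu$. Put
\[
\tilde f=\sum_\nu\mu^{-1}(x_\nu)\,\phi_\nu\in\widetilde B\otimes_{\F_q}\cL'_{d_1},
\]
which is nonzero. For $i\notin I$ we have $\phi_\nu(P_i)\in\F'$, and so $\mu(\tilde f(P_i))=\Gamma_iy_i$. This vector is an $\F'$-linear combination of vectors $a\gamma$, where $a\in S_t$ and $\gamma$ is a column of $\Gamma_i$. Each such $a\gamma$ lies in $\widetilde V_i$. Since $\mu$ is injective, $\tilde f(P_i)\in\widetilde V_i\otimes\F'$. Thus $\tilde f\in\Sol_{d_1}(\widetilde\cV)$, which contradicts Theorem~\ref{thm:descent}.
\end{proof}

\section{Avoiding Subcritical Profiles Determines All Thresholds}\label{sec:threshold}

For a linear code $\cC\subseteq\F_Q^n$ and a profile $\cV$ on $B$, let $\Sol(\cC,\cV)$ be the space of $c\in\cC\otimes B$ with $c[i]\in V_i$ for all $i$. Consider a chain $\cC_1\subset\dots\subset\cC_n$ with $\dim\cC_k=k$. We call it \emph{$(b,T,\Delta,\eta)$-faithful} if $\Sol(\cC_k,\cV)=0$ for every $k$ and every $(k/n+\eta)$-subcritical profile $\cV$ of dimension at most $b$, with at most $T$ types and width at most $\Delta$.

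\begin{theorem}\label{thm:threshold}
Suppose the chain is $(b,T,\Delta^2,\eta)$-faithful, with $n\ge1/\eta$ and $Q\ge b^2$. Let $\cV$ have dimension at most $b$ and at most $T$ types.
\begin{itemize}
\item[(a)] If $\cV$ has width at most $\Delta^2$, then $\Sol(\cC_k,\cV)\subseteq\cC_k\otimes U_{k/n+\eta}$.
\item[(b)] If $\cV$ is $b$-local with $b\ge2$ and has width at most $\Delta$, then $\cC_k$ avoids $\cV$ when $k/n<R_\cV-\eta$, and contains $\cV$ when $k/n>R_\cV+2b\eta$.
\end{itemize}
\end{theorem}

The idea of deducing containment from avoidance along a chain of codes is due to \cite{GGSW26,YZ26}. We include a proof because we need to keep track of the width.

\begin{proof}
Write $\tau_k=k/n+\eta$. For (a), project a solution to $B/U_{\tau_k}$ and apply Lemma~\ref{lem:critical}(a). The first half of (b) follows from (a) and Lemma~\ref{lem:critical}(b), since two coordinates agree on all of $U_{\tau_k}$.

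For the second half, let $\Psi_\cV(\tau)=\max_U\Phi(\cV,U,\tau)$ and $R=k/n$. We claim that every profile $\mathcal W$ to which (a) applies satisfies
\begin{equation}\label{eq:dim}
\Psi_{\mathcal W}(R)\le\dim\Sol(\cC_k,\mathcal W)\le\Psi_{\mathcal W}(R)+2b\eta n.
\end{equation}
The lower bound comes from counting constraints in $\cC_k\otimes U$. For the upper bound, put $\cC_0=0$ and let $U_\tau$ denote the critical subspace of $\mathcal W$. By (a), for each $j\le k$,
\[
\dim\Sol(\cC_j,\mathcal W)-\dim\Sol(\cC_{j-1},\mathcal W)\le\dim U_{\tau_j}\le\Psi_{\mathcal W}(\tau_{j+1})-\Psi_{\mathcal W}(\tau_j).
\]
Summing gives $\dim\Sol(\cC_k,\mathcal W)\le\Psi_{\mathcal W}(\tau_{k+1})\le\Psi_{\mathcal W}(R)+b(\eta n+1)$, which proves \eqref{eq:dim}.

Now fix $a\ne a'$. Let $h(x)=x_a-x_{a'}$ and $Z=\ker h$, and let $\mathcal W=(V_i\cap Z)_i$, a profile on $Z$. It has at most $T$ types. Let $Y$ witness the width of $\cV$. Each $V_i\cap Z$ is spanned by those of its vectors that lie in $Y\cap Z$ or have the form $h(y)y'-h(y')y$ with $y,y'\in Y$. So $\mathcal W$ has width at most $\Delta+\binom\Delta2\le\Delta^2$.

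Let $U\in\Ldist$ attain $R_\cV$. For every $W\subseteq Z$ we have $U\cap W\subsetneq U$. So \eqref{eq:super} gives
\[
\Psi_\cV(R)-\Phi(\cV,W,R)\ge\Phi(\cV,U,R)-\Phi(\cV,U\cap W,R)\ge(R-R_\cV)n>2b\eta n.
\]
By \eqref{eq:dim}, the solutions with $c_a=c_{a'}$ form a proper subspace of $\Sol(\cC_k,\cV)$. There are $\binom b2<Q$ such subspaces, so they do not cover it. Any solution outside them consists of distinct codewords.
\end{proof}

\begin{remark}
If $T$ is finite and $\Delta=bT$, we may apply (a) to $(V_i\cap U)_i$ for any subspace $U$. This gives avoidance for the row-span constrained profiles that describe curve decoding in \cite{GGSW26}, which have boundedly many types.
\end{remark}

\section{Explicit Good Configurations}\label{sec:construct}

Throughout this section, $b\ge1$, $\eps\in(0,1)$, and $D=\lceil4b/\eps\rceil$. Then (G1) holds whenever $|I_j|+g\le2n/D$ for all $j$. For finite $T$, condition (G2) is easy to arrange.

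\begin{lemma}\label{lem:conj}
Suppose that no two of the $P_i$ are conjugate under $G$, and that each has at least $m\ge2Tb/\eps$ conjugates. Then (G2) holds.
\end{lemma}

\begin{proof}
The zero set of a nonzero $w\in\cL_{bn}$ is $G$-stable and has at most $bn$ elements. So it contains at most $bn/m\le\eps n/(2T)$ of the $P_i$.
\end{proof}

We will also use the following observation. Suppose $\beta$ has degree $v$ over $\F_q$, where $v$ is a prime not dividing $q$. Then
\begin{equation}\label{eq:distinct}
\text{the elements }a+\beta^{q^t}\quad(a\in\F_q,\ 0\le t<v)\quad\text{are distinct.}
\end{equation}
Indeed, the trace of such an element determines $va$, and hence $a$.

\subsection{Reed--Solomon Codes}

\begin{proposition}\label{prop:RS}
Let $q\ge n\ge D$. A $(b,\infty,\eps)$-good configuration of $n$ points for $K=\F_q(X)$, with $M=O_{b,\eps}(1)$, can be computed in time $q^{O_{b,\eps}(1)}$.
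\end{proposition}

\begin{proof}
Let $r=2^b$. Choose $2D$ distinct primes $u_j,v_j$ that do not divide $q$ and are as small as possible subject to $u_j\ge3r+2$ and $v_j\ge2Drb/\eps$. Put $m_j=u_jv_j$, and let $\beta_j$ have degree $v_j$ over $\F_q$.

Since $bn+1\le q^2$, at most $q^{3r}$ nonzero polynomials in $\F_q[X]$ have degree at most $bn$ and at most $r$ terms. Together they have fewer than $q^{3r+2}$ roots. So exhaustive search finds $\theta_j\in\F_{q^{u_j}}$ that is a root of none of them. Then any $r$ of $1,\theta_j,\dots,\theta_j^{bn}$ are linearly independent over $\F_q$.

Let class $I_j$ consist of at most $\lceil n/D\rceil$ points of the form
\[
\theta_j(a+\beta_j),\qquad a\in\F_q,
\]
with $n$ points in total. These points lie in $\F_{q^{m_j}}\setminus\F_q$, so different classes are disjoint. Condition (G1) holds.

For (G2) we use a variant of the folded Wronskian of \cite{GK16}. Let $W\subseteq\cL_{bn}$ be an $\F_q$-subspace of dimension $r'\le r$. Take a basis $w_1,\dots,w_{r'}$ of monic polynomials with distinct degrees $e_1,\dots,e_{r'}$. Fix $j$, drop it from the notation, and define
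\[
\Xi(X)=\det\bigl(w_c(\theta^{q^t}X)\bigr)_{0\le t<r',\ c\in[r']}\in\F_{q^u}[X].
\]
The coefficient of $X^{\sum_c e_c}$ is the Moore determinant of $\theta^{e_1},\dots,\theta^{e_{r'}}$. So $\Xi$ is nonzero, and its degree is at most $rbn$.

Suppose a nonzero $w\in W$ vanishes at $\theta(a+\beta)$. Since $u$ and $v$ are coprime, some automorphism in $G$ sends $\theta$ to $\theta^q$ and fixes $\beta$. Hence $w(\theta^{q^t}(a+\beta))=0$ for all $t$, and so $\Xi(a+\beta)=0$. Using the automorphisms that fix $\F_{q^u}$, we see that $\Xi$ vanishes at all $v$ conjugates of $a+\beta$. By \eqref{eq:distinct}, this happens for at most $rbn/v$ values of $a$. Summing over the $D$ classes gives at most $\eps n/2$ points.
\end{proof}

\subsection{Curves over Constant-Size Fields}

We use the Garcia--Stichtenoth tower \cite{GS96}. Let $q=\ell^2$, and let $K_e=\F_q(x_1,\dots,x_e)$ with $x_{t+1}^\ell+x_{t+1}=x_t^\ell/(x_t^{\ell-1}+1)$. It has the following properties.
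\begin{itemize}
\item $K_e$ has degree $\ell^{e-1}$ over $\F_q(x_1)$ and genus at most $\ell^e$.
\item The pole of $x_1$ is totally ramified. Call the place above it $\infty_e$.
\item Every place $x_1=a$ with $a\in\F_q$ and $a^\ell+a\ne0$ splits completely.
\item For fixed $\ell$, the values at these split places of a basis of $\cL(t\infty_e)$ can be computed in time polynomial in $\ell^e$ and $t$ \cite{SAKSD01}.
\end{itemize}
We need many places of several prescribed degrees. As in \cite{HST13}, we obtain them from a compositum.

\begin{proposition}\label{prop:AG}
Fix $b$, $\eps$, a finite $T$, and a prime $p$. There are constants $q$ and $M\ge b^2$, with $q$ a power of $p$, that admit $(b,T,\eps)$-good configurations of infinitely many lengths $n$. For each of them, one can compute in time $n^{O(1)}$ generator matrices of nested codes $\cC_k$, $k\le n-g$, where $\cC_k$ is the evaluation code of a $k$-dimensional subspace of $\cL'_{k-1+g}$.
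\end{proposition}

\begin{proof}
Choose distinct primes $m_1,\dots,m_D\ne p$, each at least $2Tb/\eps$. Their product satisfies $M\ge2^D\ge b^2$. Let $\ell\ge8M$ be a power of $p$ with $\ell\equiv1\pmod M$, and let $q=\ell^2$. Put
\[
K=K_e(z),\qquad z^M=x_1.
\]
The pole order $\ell^{e-1}$ of $x_1$ at $\infty_e$ is coprime to $M$. So $K/K_e$ has degree $M$ and is totally ramified at $\infty_e$. The place $P_\infty$ above $\infty_e$ is rational, and $z$ has pole order $\ell^{e-1}$ there. Hence $\cL_d$ contains
\[
\cL^\circ_d=\bigoplus_{u=0}^{M-1}z^u\,\cL\Bigl(\Bigl\lfloor\frac{d-u\ell^{e-1}}{M}\Bigr\rfloor\infty_e\Bigr).
\]
Riemann's inequality on $K_e$ gives $\dim\cL^\circ_d\ge d+1-M\ell^{e-1}-M\ell^e$. So we may take $g=2M\ell^e$.

Fix $j$. Since $m_j\mid q-1$, we have $m_j(q-1)\mid q^{m_j}-1$. So exactly $(m_j-1)(q-1)$ elements $\zeta\in\F_{q^{m_j}}\setminus\F_q$ satisfy $\zeta^{m_j}\in\F_q$. For each of them, $a=\zeta^M$ lies in $\F_q^\times$. Discard those with $a^\ell+a=0$, of which there are at most $\ell M$. The rest form at least
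\[
\frac{(m_j-1)(q-1)-\ell M}{m_j}\ge\frac q4
\]
conjugacy classes, each of size $m_j$. Choose $\lceil q/4\rceil$ pairwise non-conjugate such $\zeta$.

Let $\zeta$ be a chosen element, and let $P$ be one of the $\ell^{e-1}$ places of $K_e$ above $x_1=\zeta^M$. The polynomial $Z^M-\zeta^M$ has $M$ distinct roots in $\F_Q$. So there is a unique point $(P,\zeta)$ of $K'$ above $P$ at which $z=\zeta$, and $\sigma(P,\zeta)=(P,\sigma\zeta)$ for $\sigma\in G$. Let $I_j$ consist of all these points.

This is a configuration with $|I_j|=n/D\ge\ell^{e+1}/4\ge g$, so (G1) holds. Condition (G2) follows from Lemma~\ref{lem:conj}. Finally, the spaces $\cL_d^\circ$ are nested and $\dim\cL^\circ_{k-1+g}\ge k$. We can compute their evaluations at the points, and evaluation is injective for $d<n$. Linear algebra then gives the codes $\cC_k$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:RS} and~\ref{thm:AG}}

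For Theorem~\ref{thm:RS}, put $T=\infty$. For Theorem~\ref{thm:AG}, put $\Delta=bT$. Let $\eta=\eps/(3b)$, and let $b'$ be given by Theorem~\ref{thm:width} for the parameters $(b,\Delta^2,\eta/2)$. Take a $(b',T+1,\eta/8)$-good configuration from Proposition~\ref{prop:RS} or Proposition~\ref{prop:AG}, with $n\ge\max(1/\eta,b^2)$. By (G1), $g\le\eta n/2$.

In both cases, for $k\le n-g$ the code $\cC_k$ consists of evaluations of functions in $\cL'_{k-1+g}$. If $g>0$, extend the chain arbitrarily up to $k=n$.

Suppose a profile of positive dimension is $(k/n+\eta)$-subcritical. Then $k\le n-g$, and the profile is $((k-1+g)/n+\eta/2)$-subcritical. So Theorem~\ref{thm:width} shows that the chain is $(b,T,\Delta^2,\eta)$-faithful. Since $2b\eta<\eps$, Theorem~\ref{thm:threshold}(b) gives both items. \qed

\section{Applications}\label{sec:apps}

\subsection{Proof of Theorem~\ref{thm:LD}}

List decoding needs only Theorem~\ref{thm:descent}. The combinatorial part of the next proof follows \cite{AGL24,CZ25}.

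\begin{lemma}\label{lem:LD}
For an $(L,2^{L+1},\eps)$-good configuration, the evaluation code of $\cL'_d$ is $\bigl(\frac L{L+1}(1-\frac{d+1}n-\eps),L\bigr)$ average-radius list-decodable.
\end{lemma}

\begin{proof}
Let $\tau=d/n+\eps$. Suppose that distinct $f_0,\dots,f_L\in\cL'_d$ and a word $y$ violate the claim. Put $A_i=\{a:f_a(P_i)=y_i\}$. For $S\subseteq\{0,\dots,L\}$, let
\[
\omega(S)=\sum_{i=1}^n(|A_i\cap S|-1)^+.
\]
The assumption gives $\sum_i|A_i|\ge n+L(\tau n+1)$, so $\omega(\{0,\dots,L\})>\tau nL$. Let $S$ be a minimal nonempty set with $\omega(S)>\tau n(|S|-1)$. Then $|S|\ge2$.

Consider a partition $S=S_0\sqcup\dots\sqcup S_u$ into nonempty parts, with $u\ge1$. Let $h_i$ be the number of parts that meet $A_i$. By minimality,
\begin{equation}\label{eq:partition}
\sum_i(h_i-1)^+=\omega(S)-\sum_{t=0}^u\omega(S_t)>\tau nu.
\end{equation}

Fix $a_0\in S$, and let $B=\{x\in\F_q^S:x_{a_0}=0\}$. Let $V_i\subseteq B$ consist of the vectors that are constant on $A_i\cap S$. This profile has dimension at most $L$ and at most $2^{L+1}$ types. The tuple $(f_a-f_{a_0})_{a\in S}$ is a nonzero element of $\Sol_d(\cV)$. So it suffices to show that $\cV$ is $\tau$-subcritical, since this contradicts Theorem~\ref{thm:descent}.

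Let $U\subseteq B$ have dimension $u\ge1$. The coordinate functionals $\phi_a$, $a\in S$, span the dual of $U$. Choose a complete flag $0=Z_0\subset\dots\subset Z_u$ in the dual such that each $Z_t$ is spanned by some of the $\phi_a$. Put $a$ in $S_t$ if $t$ is least with $\phi_a\in Z_t$. All $u+1$ parts are nonempty. Functionals taken from distinct parts are affinely independent, so $\dim U-\dim(U\cap V_i)\ge(h_i-1)^+$. Now \eqref{eq:partition} gives $\Phi(\cV,U,\tau)<0$.
\end{proof}

The points in Theorem~\ref{thm:LD} form a configuration for $K=\F_q(X)$ with $|I_j|\le2n/D$. By \eqref{eq:distinct}, they are pairwise non-conjugate. So the configuration is $(L,2^{L+1},\eps)$-good by Lemma~\ref{lem:conj}, and we apply Lemma~\ref{lem:LD} with $d=k-1$.

For constant-size fields, take an $(L,2^{L+1},\eps/2)$-good configuration from Proposition~\ref{prop:AG}. Then $g\le\eps n/2$, and we apply Lemma~\ref{lem:LD} with $d=k-1+g$. For $k>n-g$ the stated radius is negative, so there is nothing to prove. \qed

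\subsection{Proof of Corollary~\ref{cor:design}}

Let $c_1,\dots,c_r$ be an $E$-basis of $W$. Put
\[
Z_i=\Bigl\{x\in E^r:\sum_ax_ac_a[i]=0\Bigr\},\qquad V_i=Z_i^\perp\subseteq E^r.
\]
Then $(c_1,\dots,c_r)\in\Sol(\cC_k,\cV\otimes\F_Q)$. If $E=\F_q$, this profile has width at most $b$. If $E=\F_p$, it has at most $p^{b^2}$ types.

Let $U\subseteq E^r$ be the critical subspace of $\cV$ at rate $k/n+\eta$, where $\eta=\eps/(3b)$. By Theorem~\ref{thm:threshold}(a) and Lemma~\ref{lem:critical}(c), every vector $(c_1[i],\dots,c_r[i])$ lies in $U\otimes\F_Q$. A nonzero element of $U^\perp$ would give an $E$-linear relation among the $c_a$. Hence $U=E^r$, and so $\Phi(\cV,E^r,k/n+\eta)\ge0$. This says that $\sum_i\dim Z_i\le(k+\eta n)r$. \qed

\end{document}
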